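# The Failure of Universality below Critical Exponent Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $1<\alpha<2$ there is a combinatorial type of multimodal maps, with all critical points of exponent $\alpha$, on which renormalization is chaotic. This single type carries at least two fixed points, periodic points of every period, and uncountably many different small scale geometries.

## 1. Introduction

Do the combinatorics and the critical exponents of an infinitely renormalizable interval map determine the fine geometry of its invariant Cantor set? Coullet–Tresser and Feigenbaum proposed that they do, because the renormalizations of all maps of one stationary combinatorial type should converge to one fixed point.

For quadratic critical points this is a theorem. The unimodal case is due to Sullivan [S], McMullen [Mc] and Lyubich [Ly]. Deep renormalizations of multimodal maps are compositions of unimodal maps, and Smania [Sm1], [Sm2] proved convergence and hyperbolicity for these. All the proofs take place in the complex plane.

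Less is known for other exponents. In 1980 Collet, Eckmann and Lanford [CEL] treated period doubling with exponent close to $1$. In 1996 Martens [Ma] constructed periodic points of unimodal renormalization for every exponent $\alpha>1$ by real methods. He argued that an explanation of universality ought not to depend on the value of $\alpha$. Uniqueness and convergence have since been obtained for exponents close to even integers, by Cruz–Smania [CS] and Gorbovickis–Yampolsky [GY].

We will show that for compositions the value of the exponent is decisive. Smania's theorem holds at $\alpha=2$, and its conclusion fails at every smaller exponent.

**Theorem.** *Let $1<\alpha<2$. There are a number $n$ and a combinatorial type $\sigma$ of compositions of $n$ unimodal maps with critical exponent $\alpha$, whose renormalization operator $\mathcal R_\sigma$ has the following properties. For every $q\ge1$ the iterate $\mathcal R_\sigma^q$ has at least $2^q$ fixed points, and $\mathcal R_\sigma$ has a compact invariant set which factors onto the full shift on two symbols.*

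Section 2 contains the precise statement and two consequences. The infinitely renormalizable maps of type $\sigma$ fall into uncountably many smooth conjugacy classes. They also form a set which is not locally connected. So this topological class is not a submanifold, contrary to what the Rigidity Conjecture of Martens, Palmisano and Winckler [MPW] predicts for bounded combinatorics.

Two earlier failures of universality are related to this one. A topological class of Lorenz maps can contain both bounded and degenerate geometry [MW], and period doubling renormalization is chaotic on maps of low smoothness [CMMT]. Here the renormalizations stay in a compact set, and the phenomenon already occurs among compositions of the maps $x\mapsto v-(1+v)|x|^\alpha$.

The number $n$ is large and depends on $\alpha$. The Theorem does not decide the unimodal case $n=1$, nor the exponents $\alpha>2$.

### Outline of the Argument

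Postcritically finite maps with given combinatorics are the fixed points of Thurston's pull-back map. For polynomials this map is a contraction, see [DH]. Our main task is to find combinatorics for which it has two separated, robust sets of fixed points.

A pull-back consists of steps of one kind: choose a base point $c$ in a finite set and replace the points on one side of it by $\pm|x-c|^{1/\alpha}$. Two observations produce an unstable sequence of steps.

The first is that Möbius maps are limits of such sequences. Take a fine set of base points in $[1,\infty)$ and use them one after another from right to left. The composition converges to a Möbius map with its pole at $1$. This is the Sweeping Lemma of the appendix.

The second concerns three points $0<s<1$. Take the root at $0$, keep the points $-1,-s^{1/\alpha},s^{1/\alpha}$, and send $1$ to infinity by a Möbius map. The new triple has ratio
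$$
\iota(s)=\left(\frac{1-s^{1/\alpha}}{1+s^{1/\alpha}}\right)^2 .
$$
For $\alpha=2$ this is an involution. It comes from the Lattès maps, which are the exception to Thurston's rigidity theorem. For $\alpha<2$ the fixed point of $\iota$ is repelling.

Together these give an *amplifier*, a finite sequence of steps which expands one coordinate. Repeating it gives unbounded gain, and feeding its output back to its input costs only a fixed amount. The result is a continuous self-map of an interval whose graph crosses the diagonal at least three times. The outer crossings give two windows of parameters with the same combinatorics.

Finally, each critical orbit is made to return to a critical point after a very long time. The renormalization then has very small non-linearity, and its critical values can be prescribed. So each window is stretched over both windows. This step uses a topological fixed point argument in the spirit of [Ma].

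Sections 3, 4 and 5 deduce the Theorem from the existence of the windows. Sections 6 and 7 construct the windows from the amplifier, and section 8 constructs the amplifier.

## 2. The Renormalization Operator

Fix $1<\alpha<2$, and let $\beta=1/\alpha$ and $I=[-1,1]$. A *unimodal map* is a map of $I$ of the form
$$
x\mapsto v-(1+v)\,\phi(|x|^\alpha),
$$
with *critical value* $v\in(-1,1]$ and $\phi\in \mathrm{Diff}^2_+([0,1])$. As in [Ma], we identify $\phi$ with its non-linearity $\eta_\phi=\phi''/\phi'$ and write $|\phi|=\sup|\eta_\phi|$.

A *map of type $n$* consists of unimodal maps $f_i:I_i\to I_{i-1}$, $i=1,\dots,n$, where the $I_i$ are copies of $I$ indexed modulo $n$. We write $f=(\underline\phi,v)$ and let $f$ act on the disjoint union of the $I_i$. Its return map to $I_0$ is the multimodal map $f_1\circ\dots\circ f_n$. It is *standard* if every $\phi_i$ is the identity.

**Definition 2.1.** A map $f$ of type $n$ is *renormalizable* if there are central intervals $J_i=[-r_i,r_i]\subset I_i$ with $r_i>0$, and times $N_i\ge2$, such that

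1) the intervals $f^k(J_i)$, $0\le k<N_i$, $1\le i\le n$, are pairwise disjoint,
2) $f^{N_i}(J_i)\subset J_{i-1}$ and $f^{N_i}(\partial J_i)\subset\partial J_{i-1}$.

Rescale $J_{i-1}$ linearly onto $I$ so that $f^{N_i}(\partial J_i)$ goes to $-1$. The maps $f^{N_i}|J_i$ then form a map $\mathcal R_\sigma f$ of type $n$, the *renormalization* of $f$.

The *combinatorial type* $\sigma$ consists of the times $N_i$ and the signs of the intervals $f^k(J_i)$, $0<k<N_i$. It determines the order of any two of the intervals: iterate them until they are no longer on the same side of a critical point. Let $\mathcal W_\sigma$ be the set of maps which can be renormalized infinitely often with type $\sigma$. For the maps below the central intervals are unique (Lemma 5.1), so $\mathcal R_\sigma$ is unambiguous.

**Theorem 2.2.** *There exist $n$, $\sigma$, $\epsilon_0>0$ and disjoint compact boxes $V_0,V_1\subset(0,1]^n$ such that the sets*
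$$
\mathcal B_e=\{(\underline\phi,v)\mid v\in V_e,\ |\phi_i|<\epsilon_0 \text{ for all } i\},\qquad e=0,1,
$$
*have the following properties.*

1) *For every sequence $(e_k)_{k\ge0}$ in $\{0,1\}$ there is a standard map $f\in\mathcal W_\sigma$ with $\mathcal R_\sigma^kf\in\mathcal B_{e_k}$ for all $k$.*
2) *If the sequence has period $q$, there is a map $f$ with $\mathcal R_\sigma^qf=f$ and $\mathcal R_\sigma^kf\in\mathcal B_{e_k}$ for all $k$.*

**Corollary 2.3.** *There is a compact set $\Omega\subset\mathcal W_\sigma$ with the following properties.*

1) *$\mathcal R_\sigma:\Omega\to\Omega$ is continuous and factors onto the one-sided full shift on two symbols.*
2) *All maps in $\Omega$ are conjugate on their invariant Cantor sets, by increasing conjugacies which match the critical orbits. There are uncountably many standard maps in $\Omega$ such that none of these conjugacies between two of them extends to a $C^1$ diffeomorphism.*
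3) *$\mathcal W_\sigma$ is not locally connected at some point of $\Omega$.*

We will use the following standard facts from [MS]. Let $\psi$ be a diffeomorphism between intervals with Schwarzian derivative $S\psi\ge0$. Then $|\psi'|^{-1/2}$ is concave, $\psi$ does not expand the hyperbolic metric, and $\psi$ does not increase the cross-ratio
$$
\frac{(x_3-x_2)(x_4-x_1)}{(x_3-x_1)(x_4-x_2)},\qquad x_1<x_2<x_3<x_4 .
$$
The root $x^\beta$ has positive Schwarzian derivative.

## 3. Paths

For a map $f$ of type $n$ define $h_i^\pm:I_{i-1}\to I_i$ by
$$
h_i^\pm(y)=\pm\left(\phi_i^{-1}\Big(\frac{\max(v_i-y,0)}{1+v_i}\Big)\right)^\beta .
$$
These maps are continuous in $(f,y)$, and for $y\le v_i$ they are the inverse branches of $f_i$. The pull-back of $y$ is *strict* if $y<v_i$. Observe that $h_i^\pm(-1)=\pm1$.

A *path* is a finite sequence of signs $\gamma=(a_1,\dots,a_l)$. It defines a map
$$
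\gamma=h_l^{a_l}\circ\dots\circ h_1^{a_1}:I_0\to I_l,
$$
which depends on $f$. Given paths $\gamma_i$ ending in $I_{i-1}$, the *Thurston map* is
$$
\Theta(v)=(\gamma_1(-1),\dots,\gamma_n(-1)),
$$
computed for the standard map with critical values $v$.

The next Proposition provides the windows. Its proof is postponed to section 7.

**Proposition 3.1.** *There exist $n\ge3$, paths $\gamma_1,\dots,\gamma_n$, an index $i_0$, a number $\kappa>0$ and disjoint closed intervals $K_0,K_1\subset(\kappa,1)$ with the following property. Let*
$$
V_e=\{v\in[\kappa,1]^n\mid v_{i_0}\in K_e\},
$$
*and let $\mathrm{pr}_e$ be the nearest point projection onto $V_e$. Then every fixed point $v$ of $\mathrm{pr}_e\circ\Theta$ satisfies*

1) *$\Theta(v)=v$, and $V_e$ is a neighborhood of $v$ in $I^n$,*
2) *$v_1=v_2=v_3=1$,*
3) *every pull-back in the computation of $\gamma_i(-1)$ is strict, unless the part of $\gamma_i$ preceding it is one of the paths $\gamma_j$.*

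By Brouwer's Theorem each box contains such a point. So two different postcritically finite standard maps can have the same combinatorics. This contrasts with the monotonicity stated in [BR] for $n=1$.

## 4. The Horseshoe

Let $\Sigma$ be the compact set of standard maps given by the fixed points in Proposition 3.1. We lengthen the paths $\gamma_i$ by means of two paths of length $n$,
$$
H_0=(-,-,\dots,-),\qquad H_1=(+,+,-,\dots,-),
$$
and the maps $\pi_i=h_n^-\circ\dots\circ h_i^-:I_{i-1}\to I_0$. Put
$$
\Gamma_i=\gamma_i\circ H_0^{m_i}\circ H_1^m\circ\pi_i:I_{i-1}\to I_{i-1},\qquad Y=[-\kappa/2,\kappa/2].
$$

**Lemma 4.1.** *There exist arbitrarily small $\epsilon_0>0$, arbitrarily large $m_1,\dots,m_n$, and constants $C,c>0$, $\theta<1$, such that the following holds for all large $m$. Suppose that $|\phi_i|\le\epsilon_0$ for all $i$, and that*
$$
v=\mathrm{pr}_e\big(\Gamma_1(y_1),\dots,\Gamma_n(y_n)\big)
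$$
*for some $y_i\in I$. Then*

1) *$v_i=\Gamma_i(y_i)$, and $V_e$ is a neighborhood of $v$ in $I^n$,*
2) *$|\Gamma_i(I)|\le C\theta^m$,*
3) *all pull-backs of $Y$ along $\Gamma_i$ are strict, and the resulting intervals are at distance at least $c$ from the critical points,*
4) *on $Y$, the map $\Gamma_i$ and its initial parts have derivative and non-linearity bounded by $C$, and $|\Gamma_i'|\ge c_m$ for a constant $c_m>0$.*

*If all $\eta_{\phi_j}$ are $1$-Lipschitz, then $\eta_{\Gamma_i}$ is $C$-Lipschitz on $Y$.*

*Proof.* Let $f\in\Sigma$. By Proposition 3.1(2), $H_1$ maps $[-1,0]$ into its interior. On $(-1,0)$ its pull-backs are strict and its Schwarzian derivative is positive. So $H_1$ contracts the hyperbolic metric of $(-1,0)$ uniformly.

Hence there are a compact interval $Q\subset(-1,0)$ and a neighborhood $\mathcal N$ of $\Sigma$, in the $C^1$ topology for the $\phi_i$, with the following properties. For $f\in\mathcal N$ the interval $Q$ contains $H_1([-1,0])$ and every $\pi_i(Y)$. The map $H_1$ contracts $Q$ uniformly in the hyperbolic metric, and the pull-backs of $Q$ along $H_1$ stay away from the critical points.

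For every map with $v_i\ge\kappa$ we have
$$
1+h_i^-(y)\le\frac{e^{|\phi_i|}}{1+\kappa}\,(1+y).\tag{4.1}
$$
Put $w_i=H_1^m(\pi_i(y_i))\in[-1,0]$ and $z_i=H_0^{m_i}(w_i)$. If $\epsilon_0$ is small and the $m_i$ are large, then (4.1) shows that the $z_i$ are close to $-1$. By compactness and Proposition 3.1, the map $f$ is then close to $\Sigma$ and 1) holds. In particular $f\in\mathcal N$ and $w_i\in Q$. Also, every pull-back of $z_i$ along $\gamma_i$ is strict, except possibly those preceded by some $\gamma_j$.

We arrange that these are strict too. Let $\gamma_j$ be a proper initial part of $\gamma_i$, and suppose that $z_i$ and $z_j$ are both pulled back strictly along $\gamma_j$. We need
$$
\gamma_j(z_i)<v_j=\gamma_j(z_j).
$$
This says that $z_i$ lies on a certain side of $z_j$. The side depends only on the signs in $\gamma_j$.

Order the indices by inserting them one at a time, by increasing length of their paths. If $\gamma_i$ has proper initial parts among the $\gamma_j$, insert $i$ immediately next to the longest one, on the required side. It is then also on the required side of the shorter ones.

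Next choose $g$ with $H_0^g(0)<\min Q$, using (4.1). If $m_i\ge m_j+g$ then $z_i<z_j$. So the $m_i$ can be chosen to put the $z_i$ in the order just constructed. By induction on the length, all pull-backs of $w_i$ along $\gamma_i\circ H_0^{m_i}$ are now strict.

This argument applies to every pair $(f,w)$ such that the $\log\phi_i'$ are $\epsilon_0$-Lipschitz, $v\in V_e$, $w\in Q^n$ and $v_i=\gamma_i(H_0^{m_i}(w_i))$. These pairs form a $C^1$ compact set which does not depend on $m$. So the pull-backs of a neighborhood of $w_i$ of uniform size stay uniformly away from the critical points.

The interval $H_1^m([-1,0])$ contains $w_i$ and is exponentially small. For large $m$ it lies in this neighborhood, which gives 2) and 3). The remaining bounds follow from the chain rule, because the derivatives along $H_1^m$ decay exponentially and the number of other factors is fixed. $\square$ (Lemma 4.1)

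*Proof of Theorem 2.2.* Let $\mathcal D$ be the set of $\phi$ such that $|\phi|\le\epsilon_0/2$ and $\eta_\phi$ is $1$-Lipschitz. As a set of non-linearities it is compact and convex. Let $o_i=\pm1$ be the orientation of $\Gamma_i$, which depends only on its signs. We will choose $\bar r<\min(c,\kappa/2)$ small, then $m$ large, and then $\underline r>0$ small.

Consider the following equations for $(\underline\phi,v,r,\tilde v)\in\mathcal D^n\times V_e\times[\underline r,\bar r]^n\times[\kappa,1]^n$:
$$
v=\mathrm{pr}_e\big((\Gamma_i(o_ir_{i-1}\tilde v_i))_i\big),\qquad
r_i=\mathrm{pr}\big(h_i^+(\Gamma_i(-o_ir_{i-1}))\big).\tag{4.2}
$$
Here $\mathrm{pr}$ is the projection onto $[\underline r,\bar r]$.

Take a solution. By Lemma 4.1 the projection $\mathrm{pr}_e$ can be omitted, and
$$
c_m'\,r_{i-1}^\beta\le h_i^+(\Gamma_i(-o_ir_{i-1}))\le C'\theta^{\beta m}.
$$
Choose $m$ with $C'\theta^{\beta m}<\bar r$, and then $\underline r$ with $c_m'\underline r^\beta>\underline r$. Now $\mathrm{pr}$ can be omitted too.

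Let $J_i=[-r_i,r_i]$. By (4.2), $f(J_i)$ is the image under $\Gamma_i$ of the interval between $-o_ir_{i-1}$ and $o_ir_{i-1}\tilde v_i$. So an iterate $f^{N_i}$ maps $J_i$ into $J_{i-1}$, boundary to boundary.

The intermediate images miss the central intervals because $\bar r<c$. If two of them meet, they first enter the same central interval after the same number of iterates, so they have the same indices. Hence $f$ is renormalizable. Its type $\sigma$ is given by the signs in the $\Gamma_i$, and **does not depend on $e$**.

We have $\mathcal R_\sigma f=(\underline{\tilde\phi},\tilde v)$. Up to rescaling, $\tilde\phi_i$ is $\phi_i|[0,r_i^\alpha]$ followed by the inverse of a restriction of $\Gamma_i$ to an interval of length at most $2\bar r$. So $\eta_{\tilde\phi_i}$ and its Lipschitz constant are $O(\bar r)$, uniformly in $m$. For small $\bar r$ we get $\tilde\phi_i\in\mathcal D$.

Thus $\underline{\tilde\phi}$ is a continuous function from the closed set of solutions to the convex set $\mathcal D^n$. By Dugundji's extension theorem [Du] it extends to a continuous function $\Psi(\underline\phi,v,r,\tilde v)\in\mathcal D^n$ on the whole space.

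Given $(e_k)$, consider the compact convex set
$$
\prod_{k\ge0}\ \mathcal D^n\times V_{e_k}\times[\underline r,\bar r]^n .
$$
Define a continuous self-map as follows. Replace $(v^k,r^k)$ by the right hand sides of (4.2), evaluated at $(\underline\phi^k,v^k,r^k,v^{k+1})$. Replace $\underline\phi^{k+1}$ by the value of $\Psi$ at the same point, and replace $\underline\phi^0$ by the identity. The Schauder–Tychonoff Theorem gives a fixed point. It is an orbit of $\mathcal R_\sigma$, which proves 1).

For 2), use the same construction with $k\in\mathbb Z/q\mathbb Z$ and no special rule for $\underline\phi^0$. $\square$ (Theorem 2.2)

## 5. The Topological Class

We may assume $\epsilon_0$ is so small that $\phi(u)<u^\beta$ for $0<u<1$ whenever $|\phi|\le\epsilon_0$. Let $\mathcal B$ be the set of maps with all $|\phi_i|<\epsilon_0$.

**Lemma 5.1.** *The set $\mathcal W_\sigma\cap\mathcal B_e$ is open and closed in $\mathcal W_\sigma\cap\mathcal B$. On this set the central intervals are unique, and $\mathcal R_\sigma$ is continuous with values in $\mathcal W_\sigma\cap\mathcal B$.*

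*Proof.* Let $f\in\mathcal W_\sigma\cap\mathcal B_e$, and let $y_i$ be the image of $0\in I_i$ under $f^{N_i}$. Then $v_i=\Gamma_i(y_i)$, so Lemma 4.1 applies. Its part 1) gives the first assertion. Its part 2) gives $r_i\le\bar r$ for every choice of central intervals. As above, it follows that $|\tilde\phi_i|\le\epsilon_0/2$.

Every $\Gamma_i$ ends with a plus sign, so maps of combinatorial type $\sigma$ have positive critical values. Applied to the renormalization, this gives $o_iy_i>0$. The possible radii are exactly the solutions of
$$
r_i=h_i^+(\Gamma_i(-o_ir_{i-1})),\qquad |y_i|\le r_{i-1}\le\bar r.\tag{5.1}
$$
Here $r_i$ is strictly increasing in $r_{i-1}$. So two different solutions $r,r'$ satisfy, say, $\rho_i=r_i/r_i'<1$ for all $i$. In the renormalization defined by $r'$ we get
$$
\rho_{i-1}=(1+\tilde v_i)\tilde\phi_i(\rho_i^\alpha)-\tilde v_i\le\tilde\phi_i(\rho_i^\alpha)<\rho_i
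$$
for every $i$ modulo $n$. This is impossible.

The conditions (5.1) are closed, so their unique solution depends continuously on $f$. $\square$ (Lemma 5.1)

*Proof of Corollary 2.3.* Consider all sequences $(\underline\phi^k,v^k,r^k)_{k\ge0}$ which solve (4.2) at every level for some $(e_k)$, with $\tilde v=v^{k+1}$ and $\underline{\tilde\phi}=\underline\phi^{k+1}$. They form a compact set. Let $\Omega$ be the set of their initial maps. Theorem 2.2 and Lemma 5.1 give 1).

Let $f\in\Omega$. By Lemma 4.1(4) and induction, the intervals in the cycle of its $k$-th renormalization have length at most $2(C\bar r)^k$. We may assume $C\bar r<1$. So the cycles shrink to a Cantor set. Their order is the same for all $f$, which gives the conjugacies.

The critical orbits visit $I_{i_0-1}$ at $v_{i_0}$. By (4.1) they also visit it, at a time independent of $f$, at a point $x$ close to $-1$. If the $m_i$ are large, the ratio $v_{i_0}/|x|$ lies in one of two disjoint compact intervals according to whether $f\in\mathcal B_0$ or $f\in\mathcal B_1$.

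For $\mathcal R_\sigma^kf$ this is the ratio of two postcritical points of $f$, which tend to the critical point as $k\to\infty$. A $C^1$ conjugacy preserves such ratios asymptotically. So it forces the two sequences $(e_k)$ to agree for large $k$. There are uncountably many classes of sequences modulo this relation, which proves 2).

By Lemma 5.1 and induction, all maps in a connected subset of $\mathcal W_\sigma\cap\mathcal B$ which meets $\Omega$ have the same sequence $(e_k)$. By compactness, some $f\in\Omega$ is a limit of maps in $\Omega$ with pairwise different sequences. So $f$ has no connected neighborhood in $\mathcal W_\sigma\cap\mathcal B$. $\square$ (Corollary 2.3)

## 6. Words

A *configuration* is a finite subset of $\mathbb R$ with at least two points, labeled in increasing order. Its *shape* is its class modulo increasing affine maps.

A *step* is given by

1) a base point $c$ of the configuration,
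2) a set of points of the configuration lying on one side of $c$, which may include $c$,
3) one or both signs for each of these points, and only one sign for $c$.

The result of the step consists of the points $\pm|x-c|^\beta$. The choices are made by labels. So a step acts on all configurations of a given cardinality, and it acts continuously on their shapes. A *word* is a finite sequence of steps.

The inverse branches of the standard unimodal map with critical value $v$ are
$$
g_v^\pm(y)=\pm\Big(\frac{v-y}{1+v}\Big)^\beta,\qquad g^\pm=g_1^\pm .
$$
An *interval step* acts on a configuration in $I$ which contains $\pm1$. It has a base point $v$ and applies the maps $g_v^\pm$ to chosen points $y\le v$. The point $-1$ is always chosen with both signs. The step is *full* if $v=1$.

An *interval word* is a sequence of interval steps with positive base points. In the words below every base point is $1$, or is produced with a plus sign from a point other than the previous base point. So positivity does not depend on the input. We will often omit $\pm1$ from the notation.

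The map $g^+$ has positive Schwarzian derivative, and its second iterate maps $I$ into $[0,2^{-\beta}]$. So its iterates converge exponentially to a fixed point $p\in(0,1)$. On compact subsets of $(-1,1)$ they have uniformly bounded non-linearity.

**Lemma 6.1.** *Let $W$ be a non-empty word, $\mathcal C$ a compact set of shapes and $\xi>0$. There are an arbitrarily small interval $U$ around $p$, an interval word $\hat W$ and $c>0$ with the following properties. If $X\subset U$ has shape in $\mathcal C$ then*

1) *$\hat WX\subset U$,*
2) *the shapes of $\hat WX$ and $WX$ are $\xi$-close,*
3) *$\operatorname{diam}\hat WX\ge c\,(\operatorname{diam}X)^\beta$.*

*Proof.* Replace each step of $W$ by three operations. If the chosen points are to the right of the base point, first apply $g^+$, which reverses the order. Next perform the given step as an interval step, which affects the shape in the same way. The result lies within $O(|U|^\beta)$ of $0$. Finally apply $g^+$ a large even number of times, to return to $U$.

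Apart from the reversal, the inserted full steps change the shape by $O(|U|^\beta)$. So 2) holds for small $U$, and all intermediate shapes stay in compact sets. A full step changes the diameter by a bounded factor. Each of the other steps raises it to the power $\beta$, up to a bounded factor. This gives 3). $\square$ (Lemma 6.1)

## 7. The Existence of Two Windows

In this section we prove Proposition 3.1. We need the following Proposition, whose proof is postponed to section 8. It is the only place where $\alpha<2$ is used.

**The Amplifier Proposition 7.1.** *There exist a word $A$ which preserves the number of points, a compact set $\mathcal G$ of shapes, a ratio $s=(x_1-x_0)/(x_2-x_0)$ of three marked points, and numbers $s_*$ and $\epsilon>0$ with the following properties.*

1) *$A$ maps $\mathcal K=\mathcal G\cap\{|s-s_*|\le\epsilon\}$ into the interior of $\mathcal G$.*
2) *If $X\in\mathcal K$ and $s(X)=s_*\pm\epsilon$, then $\mp(s(AX)-s_*)>\epsilon$.*
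3) *There are a configuration $X_*\subset[0,\infty)$ and $0<\tau_0\le1/4$ such that the configurations*
$$
X_\tau=\{((1+x)^\alpha+\tau)^\beta\mid x\in X_*\},\qquad|\tau|\le\tau_0,
$$
*have shapes in the interior of $\mathcal G$, and $s(X_\tau)$ takes values below $s_*-\epsilon$ and above $s_*+\epsilon$.*

We will build an interval word which acts on $\{-1,t,1\}$. The first Lemma converts $t$ into an input for the amplifier. The second connects the output to the input.

Let $\Lambda=2\alpha$, so that $(g^-)'(-1)=1/\Lambda$. Let $Z:I\to[0,1]$ be the Koenigs coordinate of $g^-$. It is an increasing homeomorphism, smooth near $-1$ with $Z'(-1)>0$, and $Z\circ g^-=Z/\Lambda$.

**Lemma 7.2.** *Let $\delta>0$ and let $U$ be a neighborhood of $p$. There are a closed interval $T\subset(-1,-1+\delta)$ and an interval word $t\mapsto X(t)$ such that*

1) *for $t\in T$ the configuration $X(t)$ lies in $U$ and has shape in $\mathcal G$,*
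2) *$s(X(T))\supset[s_*-\epsilon,s_*+\epsilon]$,*
3) *$t$ has exactly one descendant in each configuration up to a certain step, where this descendant is the base point for the first time and is discarded.*

*Proof.* Use $M$ full steps to produce the points $(g^-)^M(t)$ and $(g^-)^{M-k}(1)$, $0\le k\le N$. Apply $g^+$ twice to these points and to $-1$. The first application takes $-1$ to $1$. The second takes it to $0$ and acts as a root based there. An even number of further applications brings the points close to $p$.

As $M\to\infty$ the diameter tends to zero, and the shape converges uniformly in $t$ to that of
$$
\{0,\ Z(t)^\beta\}\cup\{\Lambda^{\beta k}\mid 0\le k\le N\}.
$$
Apply to this limit $j-1$ steps based at $0$, keeping all points with a plus sign. We obtain
$$
\{0,\ Z(t)^\mu\}\cup\{\Lambda^{\mu k}\mid 0\le k\le N\},\qquad\mu=\beta^j .
$$
For large $j$ there is a closed interval $T\subset(-1,-1+\delta)$ on which $Z(t)^\mu$ runs through $[\frac12-\tau_0,\frac12+\tau_0]$. If $j$ and then $N$ are large, some of the points $\Lambda^{\mu k}$ approximate the set $\{\frac12+(1+x)^\alpha\mid x\in X_*\}$ as well as we wish.

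Apply one more step, based at $Z(t)^\mu=\frac12-\tau$, and keep only these approximating points. The result is uniformly close to $X_\tau$. Now realize the last $j$ steps by Lemma 6.1, take $M$ large, and use Proposition 7.1(3). $\square$ (Lemma 7.2)

**Lemma 7.3.** *For every $\ell>0$ there is $\delta>0$ with the following property. Let $(a,b)\subset[-2^{-\beta},2^{-\beta}]$ have length at least $\ell$, and let $t_*\in(-1,-1+\delta)$. Then there is an interval word $\{-1,t,1\}\mapsto\{-1,P(t),1\}$, beginning with three full steps, such that $P$ is increasing and $t_*\in P((a,b))$.*

*Proof.* The intervals $\log Z((a,b))$ lie in a fixed compact set and have length at least $4\xi$, where $\xi>0$ depends only on $\ell$.

Full steps produce the point $c=g^+((g^-)^j(1))$, which is slightly less than $1$ for large $j$. Follow them by one step based at $c$, and pull $t$ back with a minus sign throughout. This word has $k=j+2$ steps. It acts on $t$ by a map $B$ with $B(-1)=-1$ and
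$$
B'(-1)=\Lambda^{-k}e^{\xi'},\qquad \xi'=\log\frac2{1+c}.
$$
Choose $j$ so that $0<\xi'\le\xi$.

Let $P=B^l\circ(g^-)^M$ with $0\le l\le(\log\Lambda)/\xi'$. As $M\to\infty$,
$$
\log Z\circ P=\log Z+l\xi'-(M+kl)\log\Lambda+o(1)
$$
uniformly. Choose $M_0\ge3$ so that the error is less than $\xi$ for $M\ge M_0$. The numbers $l\xi'-(M+kl)\log\Lambda$ with $M\ge M_0$ are $\xi$-dense in a neighborhood of $-\infty$. Hence the intervals $P((a,b))$ cover $(-1,-1+\delta)$ for a uniform $\delta$. $\square$ (Lemma 7.3)

*Proof of Proposition 3.1.* Apply Lemma 6.1 to $A$ and $\mathcal K$ with small $\xi$. We obtain $\hat A$, $U$ and $0<\epsilon_1<\epsilon$ such that for $X\subset U$ with shape in $\mathcal K$, the shape of $\hat AX$ is in $\mathcal G$ and
$$
\pm(s(X)-s_*)\ge\epsilon_1\quad\Longrightarrow\quad\mp(s(\hat AX)-s_*)>\epsilon.\tag{7.1}
$$

By Lemma 6.1(3), the diameter along an orbit with shapes in $\mathcal K$ eventually exceeds a constant which depends only on $\hat A$. So there is $\ell>0$, also depending only on $\hat A$, with the following property. If two such configurations have ratios $s$ differing by $\epsilon-\epsilon_1$, then one of their three marked points differs by at least $2\ell$. Take $\delta$ from Lemma 7.3, and then $T$ and $X(t)$ from Lemma 7.2.

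Write $s_k(t)=s(\hat A^kX(t))$. By (7.1) and the Intermediate Value Theorem there are closed intervals $T\supset T_0\supset T_1\supset\cdots$ with
$$
s_k(T_k)=[s_*-\epsilon,s_*+\epsilon].
$$
Choose closed intervals $L_k\subset T_k$ with $s_k(L_k)=[s_*+\epsilon_1,s_*+\epsilon]$. By (7.1), $L_k$ misses $T_{k+1}$. So the $L_k$ are pairwise disjoint, and their lengths tend to zero.

On the other hand, for large $k$ one of the marked points of $\hat A^kX(t)$ moves by at least $2\ell$ as $t$ runs through $L_k$. Pass to a subsequence along which $L_k$ converges to a point $t_*\in T$, and the same marked point covers a fixed interval $[a,b]$ of length $\ell$.

Keep only this point in the last step. By changing its sign if necessary, we may assume along a further subsequence that it takes the value $a$ at some parameter in $L_k$, and the value $b$ at a larger one. Take $P$ from Lemma 7.3, and fix $k$ with $L_k\subset P((a,b))$.

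Concatenate $P$, the word of Lemma 7.2, and $\hat A^k$. This is an interval word
$$
\{-1,t,1\}\mapsto\{-1,G(t),1\}.
$$
Let $n$ be its length and $v_1(t),\dots,v_n(t)$ its base points. Since steps are defined by labels, these functions are defined and continuous for all $t\in(-1,1)$, and $v_i(t)>0$.

The last two steps show that $|G|\le2^{-\beta}$. By construction there are $t_1<t_2$ in $(a,b)$ with $G(t_1)=a$ and $G(t_2)=b$. Hence there are $-1<t_0<t_1<t_2<t_3<1$ with
$$
G(t_0)>t_0,\quad G(t_1)<t_1,\quad G(t_2)>t_2,\quad G(t_3)<t_3.\tag{7.2}
$$

Let $i_0$ be the step at which the descendant of $t$ is the base point. For $i<i_0$ the function $v_i(t)$ is constant, and $v_{i_0}(t)$ is strictly monotone. Put
$$
K_0=v_{i_0}([t_0,t_1]),\qquad K_1=v_{i_0}([t_2,t_3]),
$$
and choose $\kappa>0$ smaller than all $v_i(t)$ with $t\in[t_0,t_3]$.

We now define the paths. Give the initial points $-1$ and $1$ the paths $(-,\dots,-,-)$ and $(-,\dots,-,+)$ of length $n$. Give each of their descendants the path obtained by appending the signs used to produce it. For $i\ne i_0$ let $\gamma_i$ be the path of the base point of step $i$. The output $G$ does not descend from $t$, so it has a path. Let $\gamma_{i_0}$ be this path followed by the $i_0-1$ signs applied to $t$.

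For $i\neq i_0$ the coordinate $\Theta_i$ depends only on $v_1,\dots,v_{i-1}$. Let $v$ be a fixed point of $\mathrm{pr}_e\circ\Theta$ and write $v_{i_0}=v_{i_0}(t)$. By induction $v_i=v_i(t)$ for all $i$, and then
$$
\Theta_{i_0}(v)=v_{i_0}(G(t)).
$$
So $t$ is the projection of $G(t)$ onto $[t_0,t_1]$ if $e=0$, and onto $[t_2,t_3]$ if $e=1$. By (7.2), $t$ is an interior point and $G(t)=t$. This proves 1).

Property 2) holds by the choice of $P$. Finally, the points of a configuration are distinct. So a pull-back can fail to be strict only at the base point itself, whose path is some $\gamma_j$. This proves 3). $\square$ (Proposition 3.1)

## 8. The Amplifier

We first study the limit model. In the coordinate $s=e^{-2u}$ the map
$$
\iota(s)=\Big(\frac{1-s^\beta}{1+s^\beta}\Big)^2
$$
becomes $u\mapsto\tilde u$, where $\sinh\tilde u\cdot\sinh(2\beta u)=1$. It has a unique fixed point $s_*=e^{-2u_*}$. Because $2\beta>1$ and $x\coth x$ is increasing,
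$$
\iota'(s_*)=-\frac{2\beta\coth(2\beta u_*)}{\coth u_*}<-1,\qquad \sinh u_*<1.\tag{8.1}
$$

Put
$$
a=s_*^\beta,\qquad M(y)=\frac{y-\sqrt{s_*}}{y+\sqrt{s_*}},\qquad F(y)=|M(y)|^\alpha .
$$
Then $M$ sends $0,s_*,1,\infty$ to $-1,-a,a,1$. So $F$ maps $[0,s_*]$ diffeomorphically onto $[s_*,1]$, and it folds $[s_*,1]$ onto $[0,s_*]$. The point $s_*$ is fixed, and $|F'(s_*)|=\alpha/\sinh u_*>1$.

**Lemma 8.1.** *There is a metric $\rho(y)|dy|$ on $[0,1]$ which $F$ expands by a factor at least $\lambda>1$. The density is continuous and positive on $(0,s_*)$ and $(s_*,1)$. At each end of these intervals it is asymptotic to a positive multiple of $\mathrm{dist}^{\zeta-1}$, for some $0<\zeta<1$.*

*Proof.* In the coordinate $M$, the map $F^2|[s_*,1]$ is an even map $\Phi$ of $[-a,a]$ with two full branches. It has negative Schwarzian derivative and $|\Phi'(\pm a)|>1$. Each branch expands the hyperbolic metric, so
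$$
E(x):=|\Phi'(x)|\,\frac{a^2-x^2}{a^2-\Phi(x)^2}\ge\frac{a+|x|}{2|x|}.
$$

The metric $(a^2-x^2)^{\zeta-1}|dx|$ is expanded by the factor $E^{1-\zeta}|\Phi'|^\zeta$. For $\zeta\le1/4$ this factor is at least a constant times $|x|^{-1/2}$ near $0$. Near $\pm a$ it is bounded away from $1$, since $E\ge1$ and $|\Phi'|>1$ there. On the remaining compact set $\min E>1$, so the same holds for small $\zeta$.

Let $\lambda^2>1$ be a lower bound for the factor. This defines $\rho$ on $[s_*,1]$. On $[0,s_*]$ use $\lambda^{-1}$ times its pull-back by $F$. $\square$ (Lemma 8.1)

The form of the singularities gives the following stability. Let $b$ be an inverse branch of $F$, or the identity, on one of the two intervals. Let $\hat b$ agree with $b$ at the endpoints which $b$ sends to $\{0,s_*,1\}$. Then
$$
\frac{\hat b'}{b'}\to1\ \text{ uniformly}\quad\Longrightarrow\quad
\frac{\rho(\hat b)\,|\hat b'|}{\rho(b)\,|b'|}\to1\ \text{ uniformly},\tag{8.2}
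$$
because the distances from $\hat b$ and $b$ to the ends of the target interval have ratio tending to $1$.

*Proof of Proposition 7.1.* Let $b_*^\pm(y)=M^{-1}(\pm y^\beta)$. Define nested sets $E_0=\{0,s_*,1\}$ and
$$
E_{k+1}=b_*^-(E_k)\cup b_*^+(E_k\cap[0,s_*]).
$$
For a large $d$, to be chosen later, put
$$
\Delta=b_*^+(E_d\cap(s_*,1))\subset(1,\infty),\qquad X_*=E_d\cup\Delta .
$$
Any configuration $X$ with the same number of points has subsets $E_k$ and $\Delta$ with the same labels. We normalize it so that $E_0=\{0,s,1\}$. These are the three marked points. We call $\Delta$ the *cloud*.

The word $A$ starts with a step based at $0$. It then uses the points of $(\Delta\cup\{1\})^\beta$ as base points, from right to left, with minus signs. These later steps compose to the map $\psi$ of the Sweeping Lemma 9.1. Put
$$
b^\pm(y)=\frac{\psi(\pm y^\beta)}{\psi(s^\beta)} .
$$
The points to be kept are chosen so that $AX$ consists of
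$$
\tilde E_d=b^-(E_{d-1})\cup b^+(E_{d-1}\cap[0,s]),\qquad
\tilde\Delta=b^+(E_d\cap(s,1)).
$$
Its marked points are $0$, $\tilde s=b^-(s)$ and $1$. For $k\ge1$, the components of $[0,1]\setminus\tilde E_k$ are images under $b^\pm$ of components of $[0,1]\setminus E_{k-1}$.

By Lemma 9.1(1) there is $\theta_0>0$ such that $|(b^\pm)'|\ge2\theta_0$ for all $s$ near $s_*$ and all clouds. We may assume the same bound for $b_*^\pm$. Fix $\theta\in(1/\lambda,1)$.

Let $\omega_s$ be the homeomorphism of $[0,1]$ which is affine on $[0,s]$ and on $[s,1]$ and sends $s$ to $s_*$. Let $\|J\|$ be the $\rho$-length of $\omega_s(J)$. The set $\mathcal G$ is defined by three conditions.

a) For $k\le d$, every component $J$ of $[0,1]\setminus E_k$ satisfies
$$
|J|\ge\tfrac14\min(s_*,1-s_*)\,\theta_0^k,\qquad\|J\|\le3\,\|[0,1]\|\,\theta^k .
$$
b) $\Delta$ is $\delta$-dense in $[1,D]$, that is, it meets every closed subinterval of length $\delta$.

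c) $\Delta\subset[1,1/c]$, and the points of $\Delta\cup\{1\}$ are at least $c$ apart.

This set is compact. We choose the constants in the order $\tau_0,\epsilon,D,\delta,d,c$.

Normalize the map $x\mapsto((1+x)^\alpha+\tau)^\beta$ to fix $0$ and $1$. As $\tau\to0$ its derivative tends to $1$ uniformly on $[0,\infty)$. By (8.2) we can fix $\tau_0$ so that $X_\tau$ satisfies a) strictly, for all $|\tau|\le\tau_0$ and all $d$. The map is strictly convex for $\tau>0$ and strictly concave for $\tau<0$. So $s(X_{\tau_0})<s_*<s(X_{-\tau_0})$, and the last assertion of 3) holds for all small $\epsilon$.

Let $X\in\mathcal K$. If $D$ is large and $\delta$ is small, Lemma 9.1(3) makes $\psi$ as $C^1$ close as we wish to $2(1+x)/(1-x)$ on $[-1,(s_*+\epsilon)^\beta]$. Then $\tilde s$ is close to $\iota(s)$. By (8.1), property 2) holds if $\epsilon$ is small and $D,\delta$ are chosen accordingly.

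With such choices, (8.2) applies to the branches $\omega_{\tilde s}\circ b^\pm\circ\omega_s^{-1}$ which take values in $[0,1]$. They contract $\rho$ by a factor less than $\theta$. Hence $AX$ satisfies a) strictly.

It remains to show that the cloud reproduces itself. Decrease $\delta$ so that Lemma 9.1(2) gives a point $y_0<1$, independent of $X$ and $d$, with $b^+(y_0)>D$. By Lemma 9.1(1) the derivative of $b^+$ on $[s,(1+y_0)/2]$ is bounded independently of $X$ and $d$. By a), the gaps of $E_d$ have length $O(\theta^d)$. So for large $d$ the new cloud is $\delta/2$-dense in $[1,D]$. For the same reason, so are the clouds of the $X_\tau$.

Finally, the lower bound in a) and Lemma 9.1(1) bound the new cloud from above and its gaps from below, independently of $c$. Choose $c$ so small that these clouds, and those of the $X_\tau$, satisfy c) strictly. This proves 1) and 3). $\square$ (Proposition 7.1)

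## 9. Appendix

Let $c_1>c_2>\dots>c_J=1$. Put $\psi_1=\mathrm{id}$ and
$$
\psi_{j+1}(x)=-\big(\psi_j(c_j)-\psi_j(x)\big)^\beta,\qquad x\le c_j .
$$
Let $\psi$ be $\psi_{J+1}$, normalized affinely so that $\psi(-1)=0$ and $\psi'(-1)=1$.

**The Sweeping Lemma 9.1.**

1) *$0\le\eta_\psi(x)\le2/(1-x)$ for all $x<1$.*
2) *For every $K$ there are $y<1$ and $\delta>0$ such that $\psi(y)>K$ whenever the points $c_j$ are $\delta$-dense in $[1,2]$.*
3) *If the points $c_j$ are $\delta$-dense in $[1,D]$, then*
$$
\psi(x)\to2\,\frac{1+x}{1-x}
$$
*in $C^1$ on compact subsets of $[-1,1)$, as $\delta\to0$ and $D\to\infty$.*

*Proof.* Every $\psi_j$ is increasing and convex, and $S\psi_j\ge0$. Fix $x<1$. For $y>x$ in the domain of $\psi_j$ put
$$
\ell_j(y)=\frac{\psi_j'(x)}{\psi_j(y)-\psi_j(x)},\qquad\ell_j=\ell_j(c_j).
$$
The chain rules give
$$
\eta_\psi(x)=(1-\beta)\sum_j\ell_j,\qquad S\psi(x)=\frac{1-\beta^2}2\sum_j\ell_j^2.\tag{9.1}
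$$
The function $(\psi')^{-1/2}$ is positive and concave on $[x,1)$. This gives 1), and therefore
$$
\sum_j\ell_j\le L:=\frac2{(1-\beta)(1-x)}.\tag{9.2}
$$
We will show that all terms of this bounded sum are small. This needs two estimates.

First, for $x<y\le c_j$,
$$
0\le\ell_j(y)-\ell_{j+1}(y)\le\ell_j.\tag{9.3}
$$
Indeed, put $w=\ell_j/\ell_j(y)\in(0,1]$. Then $\ell_{j+1}(y)/\ell_j=\beta/(1-(1-w)^\beta)$, and this lies between $1/w-1$ and $1/w$.

Second, let $x<y<y'<c_i$ with $c_i-y\le y-x$ and $y'-y\le(c_i-y)/4$. The cross-ratio of these four points is at most $1/2$, and $\psi_i$ does not increase it. So
$$
\psi_i(y')-\psi_i(y)\le\tfrac12\big(\psi_i(y')-\psi_i(x)\big),
$$
which means that
$$
\ell_i(y)\le2\,\ell_i(y').\tag{9.4}
$$

Now let $x<y\le c_{j-1}$. Suppose that there are indices $i(0)<\dots<i(m)<j$ with
$$
c_{i(0)}-y\le y-x,\qquad 0<c_{i(r+1)}-y\le\tfrac14\,(c_{i(r)}-y).
$$
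By (9.3) and (9.4), for each $r<m$,
$$
\ell_j(y)\le\ell_{i(r)}(y)\le2\,\ell_{i(r)}(c_{i(r+1)})\le2\sum_{i=i(r)}^{i(r+1)}\ell_i .
$$
Summing over $r$ and using (9.2), we obtain
$$
\ell_j(y)\le\frac{4L}m.\tag{9.5}
$$

Take $x=-1$ and $j=J+1$. If $1-y$ and $\delta$ are small, then $m$ can be taken as large as we wish. Since $\psi(y)=1/\ell_{J+1}(y)$, this proves 2).

For 3), let $x$ range over a compact subset of $[-1,1)$. If $c_j>D-1$, convexity gives $\ell_j\le1/(c_j-x)\le1/(D-2)$. If $c_j\le D-1$, apply (9.5) with $y=c_j$. Here $m\to\infty$ uniformly as $\delta\to0$. So $\max_j\ell_j\to0$, and (9.1) and (9.2) give $S\psi\to0$ locally uniformly.

By 1) and the identity $\eta_\psi'=S\psi+\frac12\eta_\psi^2$, these maps are precompact in $C^2$ on compact subsets of $[-1,1)$, and every limit is a Möbius map. By 2) its pole is at $1$. The normalization at $-1$ then determines it. $\square$ (Lemma 9.1)
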